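# Regularity of $\bar\partial$ on pseudoconvex domains in the complex projective plane and analyticity of smooth Levi-flat submanifolds

Claude

*Autonomous unpublished manuscript*

Our goal is the following regularity theorem.

MAIN THEOREM. *Let $\Omega$ be a pseudoconvex domain in $\mathbf P_2$ with nonempty $C^\infty$ boundary, and let $\alpha$ be a $\bar\partial$-closed $(p,q)$-form on $\Omega$ with $q\ge1$.*

(1) *If $\alpha$ has coefficients in the Sobolev space $W^s(\Omega)$, where $s\ge0$ is an integer, then $\bar\partial u=\alpha$ has a solution with coefficients in $W^s(\Omega)$.*

(2) *If $\alpha$ is $C^\infty$ up to the boundary, then so is some solution $u$.*

*Moreover, the operator $\bar\partial_b$ of the boundary has closed range in $L^2$.*

In $\mathbf C^n$ these are theorems of Kohn [K1], [K2], [K3]. In $\mathbf P_n$ the equation is known to be solvable in $W^s$ for $s$ below a bound, at most $\frac12$, which depends on the domain ([BC], [CSW]; see [Sh]). Estimates for larger $s$ are Problem 1 in Shaw's list [Sh]. Interest in the question came from the work of Siu [S], who ruled out smooth Levi-flat hypersurfaces in $\mathbf P_n$, $n\ge3$, by solving $\bar\partial_b$ with regularity, and asked which weakly pseudoconvex hypersurfaces his method could reach.

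Kohn's method needs a strictly plurisubharmonic weight near the boundary. We show that in $\mathbf P_2$ one always exists, even without pseudoconvexity.

THEOREM 1. *Every compact $C^\infty$ real hypersurface in $\mathbf P_2$ has a neighborhood which carries a $C^\infty$ strictly plurisubharmonic function.*

Sibony identified the obstruction to such a function as a positive $\partial\bar\partial$-closed current [Sib1], and excluded it for real-analytic hypersurfaces with a strictly pseudoconvex point [Sib2]. A Levi-flat hypersurface would carry such a current, but that is only the extreme case. In a $C^\infty$ hypersurface the current could also live on a Cantor family of complex curves.

The first step of our proof is a rigidity statement which holds in any dimension and codimension. A real submanifold of codimension $r$ is *generic Levi-flat* if it is foliated by complex submanifolds of positive dimension and of complex codimension $r$ in the ambient manifold.

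THEOREM 2. *Let $M$ be a compact $C^\infty$ generic Levi-flat submanifold of a complex manifold $X$. Assume either that*

(a) *$X=\mathbf P_n$, or that*

(b) *$X$ is Kähler or of dimension two, $M$ is a hypersurface, and its foliation has no invariant transversal measure.*

*Then $M$ is real-analytic, and its foliation extends to a holomorphic foliation of a neighborhood of $M$.*

The hypothesis on measures cannot be dropped, as the preimage of a nonanalytic closed curve under a fibration shows. Real-analytic Levi-flat submanifolds of $\mathbf P_n$ were treated by Lins Neto [LN] and Ni and Wolfson [NW]. Smooth ones were treated, by different methods, by Siu [S] and Brinkschulte [Br]. By Theorem 2 the real-analytic and $C^\infty$ problems coincide, also when the leaves are curves.

The idea of the proofs is as follows. The slope of the leaves has a formal Taylor series in the normal direction, whose $j$-th coefficient is holomorphic along the leaves. Up to terms of lower order it takes values in the $j$-th power of the conormal bundle, twisted by a fixed bundle. When the normal bundle is positive, the maximum principle bounds all the coefficients in terms of finitely many, and the series converges. This resembles Hartogs' lemma and the convergence of formal functions along a positive subvariety [HM]. In $\mathbf P_2$, Lins Neto's argument then extends the leaves to a global foliation, whose normal bundle has positive self-intersection.

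For Theorem 1 we show that this self-intersection is also nonpositive. Near the leaves, the Poincaré metrics of their complement in the local transversals agree up to an integrable error. We use them as boundary data for the scalar form of the Hitchin–Simpson equation, and apply the Chern–Weil argument behind Simpson's Bogomolov inequality [H], [Sim]. Bott's vanishing theorem [BB] shows that the leaves contribute no boundary term. The integration by parts at the end is related to one of Demailly [D].

Theorem 2 is proved in Sections 1 and 2, and the other two theorems in Sections 3 to 6.

## 1. Two-sided extension of CR sections

Let $M$ be a $C^\infty$ submanifold of real codimension $r$ in a complex manifold $X$.

*Definition* 1.1. A nonempty compact set $K\subset M$ is *laminated* if about each of its points there are holomorphic coordinates $(z,w)\in\mathbf C^d\times\mathbf C^r$, $d\ge1$, with the following properties.

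(i) $M$ is parametrized by $(z,f(z,t))$ for $|z|<4$ and $t\in\mathbf R^r$, $|t|<4$, with the given point at $z=t=0$. Here $f$ is $C^\infty$ and the complex matrix $\partial f/\partial t$ is invertible.

(ii) $K$ is given by $t\in E$ for a closed set $E$, and $f$ is holomorphic in $z$ for $t\in E$.

The graphs $w=f(z,t)$, $t\in E$, are the *plaques*. We call $K$ *perfect* if either $K=M$, or $r=1$ and none of the sets $E$ has an isolated point.

If $K$ is perfect, a smooth function on $M$ which vanishes on $K$ vanishes there to infinite order. A holomorphic germ at a point of $K$ which vanishes on $K$ is zero.

The normal bundle $N=T_X^{1,0}/T_M^{1,0}$ is holomorphic along the plaques, with frame $\partial/\partial w$. We call it *positive on $K$* if it has a smooth Hermitian metric with the following property: for every $x\in K$ and nonzero $v\in N_x$, the curvature satisfies $\langle R(\xi,\bar\xi)v,v\rangle>0$ for at least one $\xi$ tangent to the plaque at $x$. Curvature does not decrease on passing to a quotient bundle (see [S, §6]), so $N$ is always positive when $X=\mathbf P_n$.

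In a chart with index $\alpha$, let $B_\alpha(\rho)$ be the set of points of $K$ with $|z|\le\rho$ and $|t|\le\rho$. Fix finitely many charts so that the sets $B_\alpha(\frac12)$ cover $K$.

LEMMA 1.2. *If $N$ is positive on $K$, there is $c>0$ with the following property. For every $(z,t)\in B_\alpha(1)$ and nonzero $v\in\mathbf C^r$ there are $\xi\in\mathbf C^d$ with $|\xi|\le1$ and an affine map $v(\zeta)$, nowhere zero for $|\zeta|\le1$, such that $v(0)=v$ and*

$$\frac1{2\pi}\int_0^{2\pi}\log|v(e^{i\theta})|_{(z+e^{i\theta}\xi,\,t)}\,d\theta\le\log|v|_{(z,t)}-c. \tag{1.2.1}$$

*When $r=1$, the same inequality holds for every holomorphic $v(\zeta)$ without zeros on the closed disc.*

*Proof.* Take a direction $\xi$ of positive curvature, and choose $v(\zeta)$ with vanishing covariant derivative at $0$. Then $\log|v(\zeta)|$ is strictly superharmonic near $0$. After rescaling $\zeta$, its mean over the unit circle is less than its value at the center. This persists under small changes of $(z,t,v)$, so compactness gives a uniform $c$. For $r=1$, another choice of $v(\zeta)$ only adds a harmonic function. □

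A *CR section* on $K$ is a collection of $C^\infty$ maps $s_\alpha$ from the charts of $M$ to $\mathbf C^m$ which are holomorphic on the plaques and compatible in the following sense. Near each $x\in K$ lying in two charts,

$$s_\alpha(y)=\Phi(y,s_\beta(y))\qquad(y\in K),$$

where $\Phi$ is holomorphic near $(x,s_\beta(x))$ in $X\times\mathbf C^m$.

PROPOSITION 1.3 (extension of CR sections). *Let $K$ be a perfect laminated set on which $N$ is positive, and let $\{s_\alpha\}$ be a CR section. Then near each point of $K$ the map $s_\alpha|K$ is the restriction of a holomorphic map defined on an open subset of $X$.*

*Proof.* In one chart, let $D_1,\dots,D_r$ be the linear combinations of the $\partial/\partial t_\nu$ with $D_\mu f_\nu=\delta_{\mu\nu}$. They commute. Define homogeneous polynomials in $v\in\mathbf C^r$ by

$$s_j(z,t)(v)=\frac1{j!}\Big(\sum_\nu v_\nu D_\nu\Big)^js\,(z,t),$$

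and let $\|s_j(z,t)\|$ be the maximum of $|s_j(z,t)(v)|$ over the unit vectors $v$ of $N$. Since $\bar\partial_zf$ and $\bar\partial_zs$ vanish to infinite order on $K$, each $s_j(z,t)$ is holomorphic in $z$ for $t\in E$. For such $t$ the map

$$P_{t,k}(z,w)=\sum_{j=0}^ks_j(z,t)\big(w-f(z,t)\big)$$

is therefore holomorphic.

Join $t$ to $t'$ by a segment $t_\lambda$, and write $w_\lambda=f(z,t_\lambda)$. Taylor's formula reads

$$s(z,t')-P_{t,k}(z,w_1)=\frac1{k!}\int_0^1\sum_{\nu_0,\dots,\nu_k}(D_{\nu_0}\cdots D_{\nu_k}s)(z,t_\lambda)\;\dot w_{\lambda,\nu_0}\prod_{l=1}^k(w_1-w_\lambda)_{\nu_l}\,d\lambda. \tag{1.3.1}$$

Thus $P_{t,k}$ agrees with $s$ on $K$ up to an error of order $k+1$ in the distance to the plaque. Because $K$ is perfect, every holomorphic germ with this property has the same Taylor coefficients in $w-f(z,t)$ up to order $k$. In particular, the coefficients $s^\alpha_j$, $j\le k$, are those of $\Phi(\cdot,P^\beta_{t,k})$.

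By compactness there are $\delta>0$ and $C\ge1$ such that, for $x\in B_\alpha(2)\cap B_\beta(\frac12)$, the map $\Phi$ is holomorphic and bounded by $C$ within distance $\delta$ of $(x,s_\beta(x))$.

*Step* 1. We claim that there is $A_0$, independent of $k$, such that for $A\ge A_0$ the bounds

$$\|s_j\|\le A^j\quad\text{on all }B_\alpha(1)\qquad(1\le j\le k)$$

imply

$$\|s_j\|\le C\,(e^{c/2}A)^j\quad\text{on all }B_\alpha(2)\qquad(1\le j\le k). \tag{1.3.2}$$

Let $x\in B_\alpha(2)$ and choose $\beta$ with $x\in B_\beta(\frac12)$. In the chart $\alpha$ consider the ball of points

$$y=(z(x),w(x)+v),\qquad|v|_x\le e^{-c/2}A^{-1}.$$

Let $x'$ be the point on the plaque of $x$ with $z_\beta(x')=z_\beta(y)$. For large $A$ it lies in $B_\beta(1)$, and

$$|w_\beta(y)-w_\beta(x')|_{x'}=(1+O(A^{-1}))\,|v|_x\le e^{-c/4}A^{-1}.$$

Let $C_j$ be the maximum of $\|s_j\|$ over all the $B_\beta(1)$. For every $J$,

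$$|P^\beta_{t,k}(y)-s_\beta(x)|\le O(A^{-1})+\sum_{j=1}^JC_jA^{-j}+\sum_{j>J}e^{-cj/4}.$$

Choosing first $J$ and then $A_0$, we make this less than $\delta/2$. Then $\Phi(y,P^\beta_{t,k}(y))$ is holomorphic and bounded by $C$ on the ball, and Cauchy's inequalities give (1.3.2).

*Step* 2. Put $A=\max_{1\le j\le k}C_j^{1/j}$ and suppose $A\ge A_0$. Choose $j$, a point $(z,t)\in B_\alpha(1)$, and a unit vector $v$ with $|s_j(z,t)(v)|=A^j$. Take $\xi$ and $v(\zeta)$ from Lemma 1.2. The function $\log|s_j(z+\zeta\xi,t)(v(\zeta))|$ is subharmonic. By (1.3.2) and (1.2.1),

$$j\log A\le\log C+j\Big(\frac c2+\log A-c\Big).$$

Hence $j\le\frac2c\log C$, and $A=C_j^{1/j}$ is bounded independently of $k$.

By Step 1 there is now $A_1$ with $\|s_j\|\le A_1^j$ on all the $B_\alpha(2)$ for every $j\ge1$. The series $P_t=\lim_kP_{t,k}$ converge and are uniformly bounded on tubes of a fixed radius about the plaques. On sufficiently thin such tubes $P^\alpha_t=\Phi(\cdot,P^\beta_t)$.

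If $K=M$, the right-hand side of (1.3.1) is at most $(C'|t'-t|)^{k+1}$ with $C'$ independent of $k$. Then $s=P_t$ on $M$ near the plaque, and the proof is finished.

*Step* 3. Let $r=1$. For distinct nearby $t,t'\in E$ put

$$g(z)=s(z,t')-P_t(z,f(z,t')),\qquad \ell(z)=|f(z,t')-f(z,t)|_{(z,t)}.$$

The map $g$ is holomorphic, and $\ell$ is uniformly comparable to $|t'-t|$. Fix a small $\ell_0>0$. Let $b_k$ be the supremum of $|g|/\ell^k$ over all charts, all $(z,t)\in B_\alpha(1)$, and all $t'$ with $0<\ell\le\ell_0$. It is finite by (1.3.1). We choose $\ell_0$ so small that $|g|\le1$ for all the pairs occurring below.

Consider $(z,t)\in B_\alpha(2)$ and $t'$ with $\ell=O(\ell_0)$. Pass to a chart $\beta$ as in Step 1, keeping the point $(z,t')$ fixed and moving $(z,t)$ along its plaque. For small $\ell_0$ we have $|g^\alpha|\le C'|g^\beta|$ and $\ell^\beta\le e^{c/2}\ell^\alpha$. Treating $\ell^\beta\le\ell_0$ and $\ell^\beta>\ell_0$ separately gives

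$$|g|\le C'\max(b_k,\ell_0^{-k})\,(e^{c/2}\ell)^k\quad\text{on }B_\alpha(2).$$

Apply the mean value inequality to $\log|g(z+\zeta\xi)|$, and apply (1.2.1) to the nowhere zero function $f(z+\zeta\xi,t')-f(z+\zeta\xi,t)$. We obtain

$$b_k\le C'e^{-ck/2}\max(b_k,\ell_0^{-k}).$$

For large $k$ this forces $b_k\le\ell_0^{-k}$, that is, $|g|\le(\ell/\ell_0)^k$. Thus $g=0$ whenever $\ell<\ell_0$, and $P_t$ is the required extension. □

## 2. Analyticity of Levi-flat submanifolds

PROPOSITION 2.1. *Let $K$ be a perfect laminated set on which $N$ is positive. Then some neighborhood of $K$ carries a nonsingular holomorphic foliation whose leaves contain the plaques of $K$. If $K=M$, then $M$ is real-analytic.*

*Proof.* The slopes $\partial f/\partial z$ form a CR section, since under a change of coordinates they transform by fractional linear maps with holomorphic coefficients. By Proposition 1.3 they extend holomorphically. The extensions are unique as germs along $K$, so they define a holomorphic field of $d$-planes near $K$. Its Frobenius tensor is holomorphic and vanishes on $K$, so the field is integrable near $K$.

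Suppose $K=M$. Choose new charts in which $w$ is constant on the leaves of the holomorphic foliation, so that $w_\alpha$ is a holomorphic function of $w_\beta$. Then the maps $\bar w_\alpha$ also form a CR section. By Proposition 1.3, the $r$-dimensional manifold $M\cap\{z=0\}$ satisfies an equation $\bar w=\sigma(w)$ with $\sigma$ holomorphic.

The kernel of the real differential of $\bar w-\sigma(w)$ contains no complex line, so this differential has rank at least $r$. Hence the solutions lie locally in a real-analytic manifold of dimension $r$, which must coincide with $M\cap\{z=0\}$. In these charts $M$ is the product of that manifold with a ball. □

*Proof of Theorem* 2. We only have to check that $N$ is positive in case (b). Let $\Delta$ be the Laplacian along the leaves of a Hermitian metric on $X$, chosen Kähler if $\dim X>2$. It is a positive multiple of the trace of $i\partial\bar\partial$ along the leaves. For a metric on $N$, the local functions $\Delta\log|\partial f/\partial t|_N$ define a global function $\lambda$ on $M$. It is a negative multiple of the trace of the curvature.

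A probability measure $m$ on $M$ is called harmonic if $\int\Delta\varphi\,dm=0$ for all smooth $\varphi$. Its Lyapunov exponent is $\int\lambda\,dm$. Deroin and Kleptsyn [DK] proved that, for a smooth codimension one foliation of a compact manifold with no invariant transversal measure, every harmonic measure has negative exponent. By the Hahn–Banach theorem there is then a smooth $\varphi$ with $\lambda+\Delta\varphi<0$ everywhere. After the norm is multiplied by $e^\varphi$, the curvature has positive trace along the leaves. □

## 3. Laminated sets in a real hypersurface

LEMMA 3.1. *Let $M$ be a compact $C^\infty$ real hypersurface in a complex surface. If no neighborhood of $M$ carries a $C^\infty$ strictly plurisubharmonic function, then $M$ contains a laminated set.*

*Proof.* By the Hahn–Banach theorem, $M$ supports a nonzero positive current $T$ of bidimension $(1,1)$ with $\partial\bar\partial T=0$ (see the proof of [Sib1, Proposition 2.1]). Let $\varrho$ be a local defining function of $M$ and $\chi$ a test function. Testing against $\chi\varrho^2$ shows that $T\wedge\partial\varrho=0$. Hence there is a nonzero positive measure $m$ on $M$ with

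$$\int\partial\bar\partial\varphi(L,\bar L)\,dm=0 \tag{3.1.1}$$

for all smooth $\varphi$, where $L$ is a unit vector of $T^{1,0}_M$. Let $K$ be the support of $m$. Taking $\varphi=\chi\varrho$ shows that the Levi form vanishes on $K$.

If $\partial\bar\partial\varphi(L,\bar L)>0$ at $x\in K$, then $\varphi|K$ cannot have a strict local maximum at $x$. Otherwise, compose $\varphi$ with a convex function which vanishes up to $\varphi(x)-\varepsilon$ and is strictly increasing afterwards. Cutting off the composite away from $x$ gives a function which violates (3.1.1).

It follows that $Lg(x)=0$ whenever $g$ is smooth and real and $g|K$ has a local maximum at $x$. If not, $\varphi=e^{Ag}-|\cdot-x|^4$ would give a contradiction for large $A$. Thus the real vector fields in the complex tangent bundle of $M$ are orthogonal to all exterior normals of the closed set $K$. By Bony's theorem [Bo] their flows preserve $K$.

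Near a point of $K$ choose coordinates in which $T^{1,0}_M$ projects isomorphically to the $z$-axis. Let $X_1,X_2$ be the complex tangential lifts of $\partial/\partial x_1,\partial/\partial x_2$, where $z=x_1+ix_2$. Their bracket projects to zero and is complex tangential on $K$, so it vanishes on $K$. Let $\gamma(t)$ parametrize $M\cap\{z=0\}$, and define $f$ by

$$(z,f(z,t))=\exp(x_2X_2)\exp(x_1X_1)\gamma(t).$$

This point is in $K$ exactly when $\gamma(t)$ is. Along orbits in $K$ the flow of $X_2$ carries $X_1$ to $X_1$. So for $\gamma(t)\in K$ the graph of $f(\cdot,t)$ is tangent to both fields and is holomorphic. After rescaling, this is a chart as in Definition 1.1. □

PROPOSITION 3.2. *Suppose that a compact $C^\infty$ real hypersurface $M\subset\mathbf P_2$ contains a laminated set. Then it contains a perfect laminated set $K$ which is a union of leaves of a holomorphic foliation of $\mathbf P_2$. The foliation has finitely many singular points, none of them on $K$.*

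*Proof.* Let $K$ be a minimal nonempty compact union of leaves of the given set. It is connected. Its nonisolated plaques form a compact union of leaves, so $K$ is either perfect or a smooth compact curve. In the second case its normal bundle $N$ would have degree zero, because $N$ is the complexification of a real line bundle on $M$. This is impossible in $\mathbf P_2$.

By Proposition 2.1 there is a holomorphic foliation on a connected neighborhood $V$ of $K$. We extend it as in [LN]. In suitable affine coordinates its slope is a meromorphic function on $V$. Near $K$ the complement of $K$ is locally the product of a disc and a planar open set. Therefore each component $G$ of $\mathbf P_2-K$ is Stein [T].

The sets $G-V$ are compact, and only finitely many are nonempty. By the Hartogs–Levi theorem, a meromorphic function defined outside a compact subset of a Stein surface agrees, outside a larger compact set, with a meromorphic function on the whole surface. So the slope extends from a neighborhood of $K$ to a rational function, which defines the required foliation. □

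## 4. Poincaré metrics transversal to the leaves

Let $D$ be the unit disc and $E$ a nonempty closed subset of $D$. Let $\mu\,|d\tau|^2$ be the complete Poincaré metric on each component of $D-E$, normalized by $\partial_\tau\partial_{\bar\tau}\log\mu=\mu$. For each $e\in E$ it dominates the Poincaré metric of $D-\{e\}$.

LEMMA 4.1 (localization). *Let $D'\subset D$ be open, let $\mu'$ be the Poincaré density of $D'-E$, and put $u=\log(\mu'/\mu)$. Then $u\ge0$, and $u$ tends to $0$ at every point $e\in E\cap D'$. Near $e$ the function $u\mu$ is integrable and $|du|\le Cu\sqrt\mu$.*

*Proof.* The Schwarz lemma gives $u\ge0$. As $\tau\to e$, the Poincaré ball about $\tau$ of any fixed radius eventually lies in $D'$. Lifting this ball to the universal covering and using the Schwarz lemma again, we get $u(\tau)\to0$. On $D'-E$ we have

$$\partial_\tau\partial_{\bar\tau}u=(e^u-1)\mu\ge u\mu.$$

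Hence $u$, extended by zero, is subharmonic on $D'$. Its Laplacian has locally finite mass, which gives the integrability.

On the lift of a unit Poincaré ball about a point near $e$, the function $u$ is a nonnegative solution of a linear equation with the bounded potential $(e^u-1)/u$. Harnack's inequality and the interior gradient estimate give the last assertion. □

LEMMA 4.2. *Suppose that $E$ has no isolated point. Let $G$ be a union of components of $D-E$ with a boundary point $e\in E$. Then $G$ has infinite Poincaré area in every neighborhood of $e$.*

*Proof.* Suppose the area is finite in a small disc $D'$ about $e$. Let $V$ be the logarithmic potential of $\mu|G\cap D'$, normalized so that $V-\log\mu$ is harmonic on $G\cap D'$. The function $V$ is bounded above on $D'$. At each $e'\in E\cap D'$, comparison with the punctured disc gives

$$V-\log\mu\le(2+o(1))\log|\tau-e'|.$$

Extended by $-\infty$ outside $G$, the function $V-\log\mu$ is therefore subharmonic on $D'$ and not identically $-\infty$. Its Lelong number is at least $2$ at every point of $E\cap D'$. Such points form a discrete set, which is a contradiction. □

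For the rest of this section and in the next, $X$ is a compact connected Kähler surface with Kähler form $\omega$. We are given a holomorphic foliation $\mathcal F$ of $X$ with finitely many singular points, and a perfect laminated set $K$ which is a union of leaves and contains no singular point. Put $Y=X-K$.

The foliation is defined by a holomorphic 1-form $\theta$ with values in its normal bundle $N_{\mathcal F}$, vanishing exactly at the singular points. To a Hermitian metric $h$ on $N_{\mathcal F}$ we associate the forms

$$\eta=ih\,\theta\wedge\bar\theta,\qquad\Theta=i\partial\bar\partial\log h.$$

Cover $K$ by finitely many foliated bidiscs with coordinates $(z_\alpha,\tau_\alpha)$, in which the leaves are $\tau_\alpha=\text{constant}$ and $K=\{\tau_\alpha\in E_\alpha\}$. The Poincaré density $\mu_\alpha$ of $D-E_\alpha$ defines a metric $h_\alpha$ off $K$ with

$$\Theta_\alpha=\eta_\alpha=i\mu_\alpha\,d\tau_\alpha\wedge d\bar\tau_\alpha.$$

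Choose smooth $\chi_\alpha\ge0$ with compact support in the bidiscs and with $\sum\chi_\alpha=1$ near $K$. Let $h_0$ be a smooth metric on $Y$ which equals $\prod h_\alpha^{\chi_\alpha}$ near $K$ and has $\Theta_0<0$ near the singular points.

We measure forms and volume on $Y$ by the metric $\omega+\eta_0$. Near $K$ it is comparable to $|dz_\alpha|^2+\mu_\alpha|d\tau_\alpha|^2$. Call a form *negligible* if its norm tends to $0$ at $K$ and is integrable near $K$.

Locally $u_{\beta\alpha}=\log(h_\beta/h_\alpha)$ is the difference of two functions as in Lemma 4.1, obtained by comparing both metrics with that of a small common transversal. Hence $u_{\beta\alpha}$, $du_{\beta\alpha}$, and $\partial\bar\partial u_{\beta\alpha}$ are locally negligible. With $U=\sum_\beta\chi_\beta u_{\beta\alpha}$ we have $\Theta_0-\eta_0=i\partial\bar\partial U+(1-e^U)\eta_\alpha$ near $K$. Therefore

$$\Theta_0-\eta_0\ \text{ is negligible.} \tag{4.2.1}$$

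We also need cutoff functions. On $D-E_\alpha$ take the characteristic function of the Poincaré 1-neighborhood of the set where the Euclidean distance to $E_\alpha$ is at least $1/j$. Average it against a fixed smooth radial probability kernel of radius 1 on the universal covering, and call the result $\rho_{\alpha,j}$. Put

$$\rho_j=1-\sum_\alpha\chi_\alpha\,\big(1-\rho_{\alpha,j}(\tau_\alpha)\big).$$

We may assume $\sum\chi_\alpha\le1$, so that $0\le\rho_j\le1$. These functions have compact support in $Y$ and equal 1 on any given compact subset of $Y$ for large $j$. The forms $d\rho_j$ and $\partial\bar\partial\rho_j$ are uniformly bounded.

LEMMA 4.3 (no residue along $K$). *The form $\Theta_0^2$ is integrable, and $\int_Y\Theta_0^2=4\pi^2\,N_{\mathcal F}\cdot N_{\mathcal F}$.*

*Proof.* Near $K$, in the frame $\partial/\partial\tau_\alpha$, the Chern connection of $h_0$ has the form $B+b+a$, where

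$$B=\sum_\beta\chi_\beta\,d\log\frac{d\tau_\beta}{d\tau_\alpha},\qquad b=\sum_\beta\chi_\beta\,\partial\log\mu_\beta,\qquad a=\sum_\beta u_{\beta\alpha}\,\partial\chi_\beta.$$

Here $B$ defines a connection which is smooth across $K$, and the forms $b$ and $a$ do not depend on $\alpha$. Both $B$ and $b$ are multiples of $d\tau_\alpha$. Both $a$ and $da$ are negligible.

For large $j$ choose $j'$ with $\rho_{j'}=1$ near the support of $\rho_j$. Replace the connection near $K$ by $B+\rho_{j'}b+\rho_ja$. This gives a smooth connection on all of $X$, whose curvature $R_j$ satisfies

$$\int_X(iR_j)^2=4\pi^2N_{\mathcal F}\cdot N_{\mathcal F}.$$

The form $R'=d(B+\rho_{j'}b)$ is divisible by $d\tau_\alpha$, so $R'\wedge R'=0$. Near $K$ we thus have

$$R_j^2=\big(2R'+d(\rho_ja)\big)\wedge d(\rho_ja).$$

On the support of $\rho_j$ we have $R'=i\Theta_0-da$, which is bounded. So $|R_j^2|\le C(|a|+|da|)$ near $K$, uniformly in $j$. Since $(iR_j)^2\to\Theta_0^2$ pointwise on $Y$, the lemma follows by dominated convergence. □

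## 5. An inequality for the normal bundle

PROPOSITION 5.1. *For $X$, $\mathcal F$, and $K$ as in Section 4, one has $N_{\mathcal F}\cdot N_{\mathcal F}\le0$.*

*Proof.* By (4.2.1), for large $A$ the form $\kappa=\Theta_0+A\omega$ is a Kähler metric on $Y$ comparable to $\omega+\eta_0$. Define

$$\Delta v=\frac{i\partial\bar\partial v\wedge\kappa}{\kappa^2},\qquad P=\frac{\eta_0\wedge\kappa}{\kappa^2},\qquad Q=\frac{\Theta_0\wedge\kappa}{\kappa^2}.$$

The functions $P$ and $Q$ are bounded, and $P-Q$ is negligible. The function $P$ is positive off the singular points and bounded below near $K$ by a positive constant. Near the singular points $Q<0$. Integrals of functions are taken with respect to $\kappa^2$.

We first find a bounded smooth solution of

$$\Delta v=e^vP-Q \tag{5.1.1}$$

with $v\in L^1$ and $dv\in L^2$. Exhaust $Y$ by smoothly bounded relatively compact open sets $Y_j$. The right-hand side of (5.1.1) is nondecreasing in $v$, so the equation has a solution $v_j$ on $Y_j$ with zero boundary values.

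At an interior maximum of $v_j$ we have $e^{v_j}P\le Q$. Such a point is not near a singular point, so the $v_j$ are uniformly bounded above. It follows that the $\Delta v_j$ are uniformly bounded.

Write the equation as $\Delta v_j=(e^{v_j}-1)P+(P-Q)$. Multiply by increasing odd approximations of the sign of $v_j$ and integrate by parts. This gives

$$\int_{Y_j}|e^{v_j}-1|\,P\le\int_Y|P-Q|<\infty. \tag{5.1.2}$$

Suppose that $m_j=\min v_j\to-\infty$ along a subsequence. Outside a fixed compact subset of $Y$ we have $Q\ge P/2>0$, so $\Delta v_j<0$ there whenever $v_j<-1$. The minimum is thus attained in that compact set, and we may assume that the minimum points converge in one component $G$ of $Y$. Harnack's inequality for $v_j-m_j\ge0$ shows that $v_j\to-\infty$ locally uniformly on $G$. Then (5.1.2) gives $\int_GP<\infty$, which contradicts Lemma 4.2.

So the $v_j$ are uniformly bounded. By (5.1.2) the $L^1$ norms of $v_j$ and $\Delta v_j$ are uniformly bounded as well. Integrating $v_j\Delta v_j$ by parts bounds the $L^2$ norms of $dv_j$. By interior estimates a subsequence converges to the desired solution $v$.

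Now let $h=e^vh_0$, so that $\eta=e^v\eta_0$ and $\Theta=\Theta_0+i\partial\bar\partial v$. Equation (5.1.1) says that $(\Theta-\eta)\wedge\kappa=0$. A real $(1,1)$-form of trace zero on a surface has nonpositive square, and $\eta^2=0$. Hence $\Theta^2\le2\,\Theta\wedge\eta$.

Off the singular points we may take $\theta=d\tau$ locally. The inequality $h\,i\partial\bar\partial\log h\le i\partial\bar\partial h$ then gives $\Theta\wedge\eta\le i\partial\bar\partial\eta$. By continuity,

$$\Theta^2\le2\,i\partial\bar\partial\eta\quad\text{on }Y. \tag{5.1.3}$$

Multiply by $\rho_j$ and integrate. The forms $\partial\bar\partial\rho_j$ are uniformly bounded, and their supports leave every compact subset of $Y$. Since $\Theta_0$ is closed and $\eta-\Theta_0=(e^v-1)\eta_0+(\eta_0-\Theta_0)$ is integrable,

$$\int\rho_j\,i\partial\bar\partial\eta=\int i\partial\bar\partial\rho_j\wedge(\eta-\Theta_0)\longrightarrow0.$$

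Since $v\in L^1$, $dv\in L^2$, and $\Theta_0$ is bounded,

$$\int\rho_j\,(\Theta^2-\Theta_0^2)=\int i\partial\bar\partial\rho_j\wedge\big(2v\,\Theta_0-i\partial v\wedge\bar\partial v\big)\longrightarrow0.$$

Thus (5.1.3) yields $\int_Y\Theta_0^2\le0$, and Lemma 4.3 completes the proof. □

## 6. Existence of the weight and regularity of $\bar\partial$

*Proof of Theorem* 1. Suppose the theorem fails for $M$. Lemma 3.1 and Proposition 3.2 give a foliation $\mathcal F$ of $\mathbf P_2$ and a set $K$ to which Proposition 5.1 applies. So $N_{\mathcal F}=\mathcal O(k)$ with $k^2\le0$, that is, $k=0$. But then $\theta$ is a nonzero holomorphic 1-form on $\mathbf P_2$, which is impossible. □

*Proof of the Main Theorem.* By Theorem 1 there is a $C^\infty$ function $\lambda$ on $\mathbf P_2$ which is strictly plurisubharmonic near $\partial\Omega$. We use two results of Kohn. They hold for any relatively compact pseudoconvex domain with $C^\infty$ boundary in a Hermitian manifold, provided that such a $\lambda$ exists.

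(i) For each integer $s\ge0$ and all sufficiently large $t$, the $\bar\partial$-Neumann problem with weight $e^{-t\lambda}$ satisfies Sobolev estimates up to order $s$ [K1]. In particular, if $\alpha\in W^s$ and $\bar\partial u=\alpha$ is solvable in $L^2$, then the solution of minimal weighted norm is in $W^s$. The weighted orthogonal projection onto $\operatorname{Ker}\bar\partial$ is bounded on $W^k$ for $k\le s$.

(ii) The operator $\bar\partial_b$ has closed range in $L^2(\partial\Omega)$ [K3].

The last assertion of the Main Theorem is (ii). On a smoothly bounded pseudoconvex domain in $\mathbf P_n$, every $\bar\partial$-closed $L^2$ form of type $(p,q)$, $q\ge1$, is $\bar\partial$-exact in $L^2$ ([BC], [CSW]; see [Sh, §2]). Together with (i) this proves (1).

For (2) we use the approximation argument of [K2]. Take solutions $u_s\in W^s$ for all $s$. Approximating by smooth forms and applying the projection in (i), we see that the $\bar\partial$-closed forms in $W^{s+1}$ are dense among the $\bar\partial$-closed forms in $W^s$. So we may correct $u_1,u_2,\dots$ successively by $\bar\partial$-closed forms to achieve $\|u_{s+1}-u_s\|_{W^s}\le2^{-s}$. The limit is a solution which lies in every $W^s$. □

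## 7. Remarks on higher dimensions

The proof of Theorem 1 uses dimension two in Lemma 3.1, where the support of the current turns out to be a union of complex hypersurfaces. In $\mathbf P_n$ with $n\ge3$ the null directions of the Levi form may have higher codimension, and Sections 4 and 5 do not apply. We make no claim about the Main Theorem in those dimensions.

Sections 1 and 2 have no such restriction. Let $X$ be an irreducible compact Hermitian symmetric manifold whose bisectional curvature has degree of nondegeneracy $s$ in the sense of [S, Definition 2.3]. The normal bundle of a generic Levi-flat submanifold of $X$ is positive as soon as the leaves have dimension at least $s$. By Proposition 2.1, every compact $C^\infty$ submanifold of this kind is real-analytic. Whether $\mathbf P_n$, $n\ge3$, contains a compact generic Levi-flat submanifold whose leaves are curves is not decided here.
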